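\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Sc}{\operatorname{R}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Hess}{\nabla^2}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title[Integral of the curvature tensor]{Integral of the Curvature Tensor under a Lower Ricci Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a complete $n$-manifold with $\Ric\geq0$, we prove that the $L^p$ mean of
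the full curvature tensor over any ball $B$ of radius $r$ is at most
$C(n,p)\,r^{n-2}/\Vol B$, for $0<p<\frac12$. Thus the inequality proposed by
Yau and Naber, which fails for the scalar curvature at $p=1$, holds for the
whole Riemann tensor at these exponents. No noncollapsing assumption is needed.
As a consequence, Gromov's codimension-two volume bound remains true when
$\Sc\geq1$ is weakened to $|\Rm|\geq1$. For noncollapsed manifolds with Ricci
curvature bounded below, we bound $\Rm$ in $L^p$ for every $p<1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask how much curvature a ball can carry when only its Ricci tensor is
bounded below. Yau \cite[Problem~9]{Yau} asked whether
$r^{2-n}\int_{B_x(r)}\Sc\dd\mu$ stays bounded as $r\to\infty$ on a complete
manifold with $\Ric\geq0$. Naber's local version
\cite[Conjecture~3.5]{Naber} can be written as
\begin{align}
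 \Ric\geq-\Lambda g,\quad \Lambda r^2\leq1
 \quad\Longrightarrow\quad
 \fint_{B_x(r)}\Sc\dd\mu\leq C(n)\frac{r^{n-2}}{\Vol B_x(r)},
 \label{eq:Yau}
\end{align}
where $\fint$ denotes the average. Petrunin \cite{Petrunin} proved this
inequality under a lower bound on sectional curvature. In that setting it
bounds the full curvature tensor $\Rm$ as well.

Guoyi Xu \cite{Xu} and, independently, Tianze Hao and Jintian Zhu
\cite{HaoZhu} answered Yau's question negatively on $\R^3$. In particular
\eqref{eq:Yau} is false. Xu's examples are volume collapsed. They raise the
question of what part of \eqref{eq:Yau} survives.

Several estimates are known under the noncollapsing assumption
$\Vol B_x(1)\geq v>0$. For Einstein manifolds with bounded Einstein constant,
Cheeger and Naber \cite{CN13} bounded $\Rm$ in $L^p$ for $p<1$. Under a
two-sided Ricci bound they later reached every $p<2$ \cite{CN15}, and Wenshuai
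Jiang and Naber \cite{JN} reached $p=2$. Under the lower bound
$\Ric\geq-\Lambda g$ alone, an estimate of Jiang and Naber, announced in
\cite[Theorem~2.17]{Naber} (see also \cite[Theorem~1.7]{CM}), gives
\begin{align}
 \fint_{B_x(1)}|\Ric|^p\dd\mu\leq C(n,\Lambda,v,p),\qquad 0<p<1.
 \label{eq:JN}
\end{align}
Wenshuai Jiang and Gang Liu \cite{JL} obtained $p=1$ for K\"ahler manifolds.
The last two estimates do not involve the Weyl tensor, on which a Ricci bound
imposes no pointwise restriction when $n\geq4$.

Without noncollapsing, one consequence of \eqref{eq:Yau} is known to be true.
It is Gromov's conjecture \cite{Gromov}
\begin{align}
 \Ric\geq0,\quad\Sc\geq1
 \quad\Longrightarrow\quad \Vol B_x(r)\leq C(n)r^{n-2},
 \label{eq:Gromov}
\end{align}
proved recently by Jian Ge \cite{Ge}, by Bochao Kong and Xingyu Zhu \cite{KZ},
and by Antonelli \cite{Antonelli}.

Our main theorem says that \eqref{eq:Yau} becomes true, for the entire
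curvature tensor, once the arithmetic mean is replaced by a lower power mean.
All manifolds are smooth, connected and without boundary, and $n\geq3$.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$ be complete with $\Ric\geq-\Lambda g$, $\Lambda\geq0$, and let
$0<p<\frac12$. For every $x\in M$ and every $r>0$ with $\Lambda r^2\leq1$,
\begin{align}
 \left(\fint_{B_x(r)}|\Rm|^p\dd\mu\right)^{1/p}
 \leq C(n,p)\frac{r^{n-2}}{\Vol B_x(r)}.
 \label{eq:main}
\end{align}
In particular, $\int_{B_x(r)}|\Rm|^p\dd\mu\leq C(n,p)r^{n-2p}$.
\end{theorem}

The dependence on the radius and the volume is optimal. On the product of
$\R^{n-2}$ with a round two-sphere of any radius at most $r$, the two sides of
\eqref{eq:main} are comparable. The theorem also shows that the sign of the
scalar curvature plays no role in \eqref{eq:Gromov}: curvature of any kind
costs two dimensions of volume growth.

\begin{corollary}\label{cor:volume}
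Let $(M^n,g)$ be complete with $\Ric\geq0$. If $|\Rm|\geq1$ on a subset of
$B_x(r)$ of volume at least $\theta\Vol B_x(r)$, where $\theta>0$, then
\begin{align*}
 \Vol B_x(r)\leq C(n)\theta^{-3}r^{n-2}.
\end{align*}
\end{corollary}

In the noncollapsed case we extend \eqref{eq:JN} from $\Ric$ to $\Rm$ with no
loss in the exponent.

\begin{theorem}\label{thm:noncollapsed}
Let $(M^n,g)$ be complete with $\Ric\geq-\Lambda g$ and
$\Vol B_x(1)\geq v>0$. Then
\begin{align*}
 \fint_{B_x(1)}|\Rm|^p\dd\mu\leq C(n,\Lambda,v,p)\qquad\text{for all }0<p<1.
\end{align*}
\end{theorem}

For $n\geq4$ we know of no earlier a priori bound for a positive power of
$|\Rm|$ under only a lower Ricci bound, even with noncollapsing.
Theorem~\ref{thm:noncollapsed} fails for $p>1$, as one sees by rounding the tip
of a two-dimensional cone and multiplying by $\R^{n-2}$.
Theorem~\ref{thm:main} fails for $p=1$ by \cite{Xu,HaoZhu}. We do not decide
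the range $\frac12\leq p<1$ in Theorem~\ref{thm:main}, or the endpoint $p=1$ in
Theorem~\ref{thm:noncollapsed}.

The proof has two parts. For harmonic $u$ and $w$, Bochner's formula puts
$\Delta\langle\nabla u,\nabla w\rangle$ in $L^1$. A weak-type
Calder\'on--Zygmund inequality then controls the Hessian of this function, and
these Hessians determine the curvature along harmonic gradients.
Section~\ref{sec:harmonic} gives a form of this estimate that is linear in the
Hessians of $n-1$ of the functions. Sections~\ref{sec:splitting}
and~\ref{sec:global} produce independent harmonic gradients one at a time.
Given $k$ of them, we descend at each point to the first scale at which they
fail to separate points. A distance function supplies a further direction at
that scale, and the scales obey a $k$-dimensional packing bound. The case
$k=n-2$ accounts for the factor $r^{n-2}$ in \eqref{eq:main}.

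Several ingredients are borrowed. Calder\'on--Zygmund estimates for the Hessian
below the exponent two, under a lower Ricci bound, are due to Cao, Cheng and
Thalmaier \cite{CCT}. Our short proof of the weak-type form uses an obstacle
problem, a known device related to partial balayage. Splitting maps, and their
propagation by weighted maximal functions, come from \cite{CC96,CN15,BNS}.
Descending to the scale of a collapsed fibre is the idea of the rescaling
theorem of Kapovitch and Wilking \cite{KW}. The incompatibility of $n-1$ almost
parallel directions with large scalar curvature underlies the proofs of
\eqref{eq:Gromov}, whose results we do not use.

\section{Curvature along harmonic gradients}\label{sec:harmonic}

From now on $(M^n,g)$ is complete, $\Ric\geq-g$, and $0<p<1$. Unless other
dependence is indicated, $C$ depends only on $n$ and $p$. We write
$|A|=\Vol A$, and $\lambda B=B_x(\lambda r)$ if $B=B_x(r)$. The Gram matrix of
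a map $u=(u_1,\dots,u_k)$ is
$\Gamma(u)=(\langle\nabla u_a,\nabla u_b\rangle)_{a,b}$.
The standard facts (A1)--(A6) are collected in the Appendix.

\begin{lemma}\label{lem:weak}
For $F\in C_c^\infty(M)$ and $\lambda>0$,
\begin{align*}
 \bigl|\{|\Hess F|>\lambda\}\bigr|\leq\frac3\lambda\int_M|F-\Delta F|.
\end{align*}
\end{lemma}

\begin{proof}
Put $f=F-\Delta F$. The functional
\begin{align*}
 J(v)=\int_M\Bigl(\tfrac12|\nabla v|^2+\tfrac12v^2-fv+\lambda|v|\Bigr)
 \in(-\infty,\infty]
\end{align*}
is convex, coercive and lower semicontinuous on $H^1(M)$. Let $v$ be its
minimizer, and let $\zeta=f-v+\Delta v$ as a distribution. Variations in a
direction $\psi\in C_c^\infty(M)$ give
$|\langle\zeta,\psi\rangle|\leq\lambda\int|\psi|$. Hence $\zeta$ is a function
with $|\zeta|\leq\lambda$, and $v\in W^{2,2}_{\rm loc}$.

Replacing $v$ by $\operatorname{sgn}(v)(|v|-\tau)_+$ does not increase the
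quadratic part of $J$. By minimality,
$\lambda\int\min\{|v|,\tau\}\leq\tau\int|f|$. Dividing by $\tau$ and letting
$\tau\to0$ gives
\begin{align*}
 \lambda\,|\{v\neq0\}|\leq\int|f|.
\end{align*}
Almost everywhere on $\{v=0\}$ we have $\Hess v=0$, and so $\zeta=f$. It
follows that $\int\zeta^2\leq2\lambda\int|f|$.

The function $F_0=F-v\in H^1(M)$ solves $F_0-\Delta F_0=\zeta$. Since
$C_c^\infty(M)$ is a core for the Laplacian of a complete manifold, the
integrated Bochner formula applies to $F_0$:
\begin{align*}
 \int|\Hess F_0|^2\leq\int\bigl((\Delta F_0)^2+|\nabla F_0|^2\bigr)
 \leq\int\zeta^2\leq2\lambda\int|f|.
\end{align*}
Up to a null set, $\{|\Hess F|>\lambda\}$ lies in
$\{v\neq0\}\cup\{|\Hess F_0|>\lambda\}$. Chebyshev's inequality finishes the
proof.
\end{proof}

We use Kolmogorov's inequality in the following form. If $f\geq0$ and
$|B\cap\{f>\lambda\}|\leq a|B|/\lambda$ for all $\lambda>0$, then
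$(\fint_Bf^p)^{1/p}\leq Ca$.

\begin{lemma}\label{lem:local}
Let $B$ have radius in $[1,4]$, with $3B\neq M$, and let $F$ be smooth near
$\overline{2B}$. Write $F=P+q$, where $P$ is harmonic on $2B$ and
$q\in H^1_0(2B)$. Put $m=\fint_{2B}|\Delta F|$. Then
\begin{align}
 \fint_{2B}(|q|+|\nabla q|)+\Bigl(\fint_B|\Hess q|^p\Bigr)^{1/p}&\leq Cm,
 \label{eq:potential}\\
 \fint_B|\nabla F|+\Bigl(\fint_B|\Hess F|^p\Bigr)^{1/p}
 &\leq Cm+C\fint_{2B}|F|.
 \label{eq:interior}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{eq:potential} we may assume $m>0$. We use Stampacchia's truncation
$q_\tau=\max\{-\tau,\min\{q,\tau\}\}$. Testing $\Delta q=\Delta F$ with
$q_\tau$ gives $\fint_{2B}|\nabla q_\tau|^2\leq\tau m$. By (A2),
\begin{align*}
 \frac{|\{|q|\geq\tau\}|}{|2B|}\leq C\Bigl(\frac m\tau\Bigr)^{\frac n{n-2}},
 \qquad
 \frac{|\{|\nabla q|>\lambda\}|}{|2B|}
 \leq\frac{\tau m}{\lambda^2}+C\Bigl(\frac m\tau\Bigr)^{\frac n{n-2}}.
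\end{align*}
With $\tau=m(\lambda/m)^{(n-2)/(n-1)}$, the last bound becomes
$C(m/\lambda)^{n/(n-1)}$. Integrating these two distribution functions bounds
the first term of \eqref{eq:potential}.

Let $\varphi$ be the cutoff (A4) for $B\subset2B$. Then
$\int|\varphi q-\Delta(\varphi q)|\leq Cm|B|$. Lemma~\ref{lem:weak} and
Kolmogorov's inequality bound the second term of \eqref{eq:potential}.

Finally, (A3) and (A4) give
\begin{align*}
 \sup_B|\nabla P|+\Bigl(\fint_B|\Hess P|^2\Bigr)^{1/2}
 \leq C\fint_{2B}|P|\leq Cm+C\fint_{2B}|F|,
\end{align*}
and \eqref{eq:interior} follows.
\end{proof}

For a harmonic map $u$, define
\begin{align*}
 e_u=|\Hess u|^2+\sum_a(\Ric+g)(\nabla u_a,\nabla u_a)+1\geq1.
\end{align*}
If $B$ has radius $r\leq1$ and $|\nabla u|\leq L$ on $20B$, then (A4) gives
\begin{align}
 \fint_{8B}e_u\leq C(n,L)r^{-2}.
 \label{eq:energy}
\end{align}

\begin{proposition}\label{prop:curvature}
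Let $B$ have radius $r\leq1$. Let $u:20B\to\R^{n-1}$ and $w:20B\to\R^n$ be
harmonic, with $|\nabla u|,|\nabla w|\leq L$. Put
$\Omega=B\cap\{\Gamma(u)\geq\frac12I\}\cap\{\Gamma(w)\geq\frac12I\}$. Then
\begin{align}
 \int_\Omega|\Rm|^p
 \leq C(n,p,L)\,|B|\,r^{-p}\Bigl(\fint_{8B}e_u\Bigr)^{p/2}.
 \label{eq:curvature}
\end{align}
\end{proposition}

\begin{proof}
In this proof $C$ may depend on $L$. We may assume $\Omega\neq\emptyset$. Then
$u$ is not constant, so $20B\neq M$. Rescale the metric and the maps so that
$B$ has radius one and the gradients keep their lengths. Now
$\Ric\geq-\kappa g$ with $\kappa=r^2\leq1$, and $e_u$ is replaced by
\begin{align*}
 e=|\Hess u|^2+\sum_a(\Ric+\kappa g)(\nabla u_a,\nabla u_a)+\kappa.
\end{align*}
Put $h=(\fint_{8B}e)^{1/2}$. Call a tensor $T$ \emph{small} if
$(\fint_B|T|^p)^{1/p}\leq Ch$. Finite sums of small tensors are small, and we
must show that $\mathbf 1_\Omega\Rm$ is small. By (A4) and Cauchy--Schwarz,
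\begin{align}
 |\Hess u|\,(1+|\Hess u|+|\Hess w|)\quad\text{is small}.
 \label{eq:products}
\end{align}

Write $U_a=\nabla u_a$. For a harmonic function $P$, Bochner's formula reads
$\Delta\langle U_a,\nabla P\rangle
=2\langle\Hess u_a,\Hess P\rangle+2\Ric(U_a,\nabla P)$.
Cauchy--Schwarz for the nonnegative form $\Ric+\kappa g$ yields
\begin{align}
 |\Delta\langle U_a,\nabla P\rangle|
 \leq Ce^{1/2}\bigl(|\Hess P|^2+(\Ric+g)(\nabla P,\nabla P)
 +|\nabla P|^2\bigr)^{1/2}.
 \label{eq:mixed}
\end{align}
Let $W$ be the gradient of one component of $w$. Set
$Q_{bc}=\langle U_b,U_c\rangle$, $Q_c=\langle U_c,W\rangle$, and
\begin{align}
 \Psi=\langle U_b,\nabla Q_c\rangle-\langle U_c,\nabla Q_b\rangle
 =\Hess u_c(U_b,W)-\Hess u_b(U_c,W).
 \label{eq:Psi}
\end{align}
The Hessian of $w$ cancels in \eqref{eq:Psi}. Moreover,
\begin{align}
 2\Hess u_c(U_b,W)=\langle W,\nabla Q_{bc}\rangle+\Psi.
 \label{eq:Koszul}
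\end{align}

\textbf{Step (1). The first term of \eqref{eq:Koszul}.}
By \eqref{eq:mixed} and (A4), $\fint_{2B}|\Delta Q_{bc}|\leq Ch$. Also
$|\nabla Q_{bc}|\leq C|\Hess u|$. Subtract from $Q_{bc}$ its mean over $2B$,
and apply the Poincar\'e inequality and \eqref{eq:interior}. This shows that
$\Hess Q_{bc}$ is small. By \eqref{eq:products}, so is
$\nabla\langle W,\nabla Q_{bc}\rangle$.

\textbf{Step (2). The second term of \eqref{eq:Koszul}.}
Again $\fint_{8B}|\Delta Q_c|\leq Ch$ by \eqref{eq:mixed}.
Lemma~\ref{lem:local} for the ball $4B$ gives $Q_c=P_c+q_c$ on $8B$, where
$\fint_{8B}|\nabla q_c|\leq Ch$ and $\Hess q_c$ is small. The maximum principle
gives $|P_c|\leq C$, so $|\nabla P_c|\leq C$ on $4B$ by (A3). Put
\begin{align*}
 \Psi_0=\langle U_b,\nabla P_c\rangle-\langle U_c,\nabla P_b\rangle
 =\Psi-\langle U_b,\nabla q_c\rangle+\langle U_c,\nabla q_b\rangle.
\end{align*}
The first expression, with \eqref{eq:mixed} and (A4), gives
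$\fint_{2B}|\Delta\Psi_0|\leq Ch$. The second expression, with
$|\Psi|\leq C|\Hess u|$, gives $\fint_{2B}|\Psi_0|\leq Ch$. Thus
$\nabla\Psi_0$ is small by \eqref{eq:interior}. On $B$ we also have
\begin{align*}
 |\nabla\langle U_b,\nabla q_c\rangle|\leq C|\Hess q_c|+|\Hess u||\nabla q_c|,
 \qquad |\nabla q_c|\leq C(1+|\Hess u|+|\Hess w|).
\end{align*}
Hence $\nabla\Psi$ is small, by \eqref{eq:products}.

\textbf{Step (3). Recovery of the curvature.}
By Steps (1) and (2), each function $\Hess u_c(U_b,W)$ has small gradient. The
Ricci identity
\begin{align*}
 \langle\Rm(U_a,U_b)U_c,W\rangle
 =(\nabla_{U_a}\Hess u_c)(U_b,W)-(\nabla_{U_b}\Hess u_c)(U_a,W)
\end{align*}
and \eqref{eq:products} show that its left side is small. The functions
$\Ric(U_a,U_b)$ are small too, since they are bounded by $Ce$ and $h\leq C$.

At a point of $\Omega$, choose an orthonormal basis whose first $n-1$ vectors
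span the same hyperplane as the $U_a$. The bounds on $\Gamma(u)$ and
$\Gamma(w)$ show that the functions just estimated control $R_{abc\alpha}$ and
$\Ric_{ab}$ for $a,b,c<n$ and $\alpha\leq n$. Up to the symmetries of $\Rm$,
the only remaining components are
$R_{annb}=\Ric_{ab}-\sum_{c<n}R_{accb}$. Therefore $\mathbf 1_\Omega\Rm$ is
small, and scaling back gives \eqref{eq:curvature}.
\end{proof}

\section{Splitting maps and the choice of a new direction}\label{sec:splitting}

A ball $B$ is \emph{$(k,\delta)$-split} if there is a harmonic map
$u:B\to\R^k$ with $\fint_B|\Gamma(u)-I|\leq\delta$. Define
\begin{align*}
 \cG_k(\delta,r)=\{z\in M: B_z(t)\text{ is $(k,\delta)$-split for all }
 0<t\leq100r\}.
\end{align*}
This set grows as $r$ decreases. We allow $k=0$, with $u$ the constant map to
$\R^0$, so that $\cG_0(\delta,r)=M$.

For a subset $A$ of a ball $B$ of radius $r$, put
\begin{align}
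 \cH_B(A)=\inf\sum_i\frac{|B_i|}{|B|}\Bigl(\frac r{r_i}\Bigr)^{2p}.
 \label{eq:content}
\end{align}
The infimum is over countable covers of $A$ by balls $B_i$ which meet $A$ and
have radii $r_i\leq r$. By (A1), a ball of radius $r_i\leq8r$ meeting $B$
satisfies
\begin{align}
 \frac{|B_i|}{|B|}\Bigl(\frac r{r_i}\Bigr)^{2p}
 \geq C^{-1}\Bigl(\frac{r_i}r\Bigr)^{n-2p}.
 \label{eq:small-radii}
\end{align}
Thus a small sum in \eqref{eq:content} forces every ratio $r_i/r$ to be small.

\begin{lemma}\label{lem:propagation}
There are $L=L(n)\geq1$ and $\bar\delta=\bar\delta(n,p)\in(0,\frac14)$ with the
following property. Let $k\leq n$ and $r^2\leq\delta\leq\bar\delta$, and let
$B$ be a ball of radius $r$ which meets $\cG_k(\delta,r)$. Then there are a
harmonic map $u:20B\to\R^k$ with $|\nabla u|\leq L$ and a set $E\subset B$ with
$\cH_B(E)\leq C\delta^{1/2}$ such that
\begin{align}
 \fint_{B_z(t)}\bigl(|\Gamma(u)-I|+t^2|\Hess u|^2\bigr)\leq C\delta^{1/4}
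 \qquad(z\in B\setminus E,\ 0<t\leq8r).
 \label{eq:propagation}
\end{align}
Moreover, $\Gamma(u)\geq\frac12I$ on $B\setminus E$.
\end{lemma}

\begin{proof}
Take a splitting map $u$ on a ball of radius $100r$ centered in $B$. Then
$\fint_{40B}|\Gamma(u)-I|\leq C(n)\delta$. By (A3) and (A4),
\begin{align*}
 \sup_{20B}|\nabla u|\leq L(n),\qquad r^2\fint_{10B}|\Hess u|^2\leq C\delta.
\end{align*}
Let $E$ consist of the points $z\in B$ such that, for some $t\leq8r$,
\begin{align*}
 t^2\fint_{B_z(t)}|\Hess u|^2>\delta^{1/2}(t/r)^{2-2p}.
\end{align*}
For such a ball,
$|B_z(t)|(r/t)^{2p}\leq\delta^{-1/2}r^2\int_{B_z(t)}|\Hess u|^2$.
By \eqref{eq:small-radii}, $5t\leq r$ if $\bar\delta$ is small. Vitali's
covering lemma then gives $\cH_B(E)\leq C\delta^{1/2}$.

If $z\notin E$, the Poincar\'e inequality bounds the mean oscillation of
$\Gamma(u)$ on $B_z(t)$ by $C\delta^{1/4}(t/r)^{1-p}$. These bounds are
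summable over dyadic scales, and the mean of $\Gamma(u)$ on $B_z(8r)$ is within
$C\delta$ of $I$. This proves \eqref{eq:propagation}. Letting $t\to0$ proves
the last assertion, after decreasing $\bar\delta$.
\end{proof}

We fix this value of $L$ and put $c_0=1/(100L)$. The next lemma finds a new
direction wherever $u$ fails to separate points. The restriction $p<\frac12$
arises because a cut locus may have codimension one.

\begin{lemma}\label{lem:new-direction}
Let $p<\frac12$ and $\varepsilon,\delta'>0$. There are $\eta>0$ and
$\rho\in(0,c_0/2)$, depending only on $n,p,\varepsilon,\delta'$, with the
following property. Let $0\leq k<n$ and $0<s=d(z,z')\leq1$. Let
$u:B_z(4s)\to\R^k$ be harmonic, with $|\nabla u|\leq L$ and
\begin{align*}
 \fint_{B_z(4s)}\bigl(|\Gamma(u)-I|+s^2|\Hess u|^2\bigr)\leq\eta,
 \qquad |u(z)-u(z')|\leq\frac s2.
\end{align*}
Then the ball $B'=B_z(c_0s)$ satisfies
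$\cH_{B'}\bigl(B'\setminus\cG_{k+1}(\delta',\rho s)\bigr)<\varepsilon$.
\end{lemma}

\begin{proof}
Rescale so that $s=1$; this preserves $\Ric\geq-g$. Put
$\gamma=(1-2p)/2>0$. We will choose $\tau\in(0,c_0/5)$ small, and then
$\eta\leq1$.

\textbf{Step (1). A transversal distance function.}
For $y\in2B'$ and $y'\in B_{z'}(c_0)$,
\begin{align*}
 |u(y)-u(y')|\leq\tfrac12+3Lc_0\leq\tfrac34(1-3c_0)\leq\tfrac34d(y,y').
\end{align*}
Let $\xi$ be a minimizing unit-speed geodesic from $y'$ to $y$. The mean of
$(u\circ\xi)'$ has norm at most $\frac34$, so its final value has norm at most
$\frac34+\int_\xi|\Hess u|$. By the segment inequality (A5), we can choose $y'$
so that $b=d(y',\cdot)$ satisfies
\begin{align}
 \fint_{2B'}\bigl(|du(\nabla b)|-\tfrac34\bigr)_+\leq C\eta^{1/2}.
 \label{eq:transversal}
\end{align}

\textbf{Step (2). The exceptional set.}
On $4B'$ we have $b\geq\frac12$. By (A6), $C\dd\mu-\Delta b$ is a nonnegative
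measure there. Test it with a cutoff and use $|\nabla b|=1$. It follows that
the measure
\begin{align*}
 \sigma=|\Delta b|+|\Hess u|^2\dd\mu
\end{align*}
satisfies $\sigma(2B')\leq C|B'|$. Let $E'$ be the set of $y\in B'$ at which
the following condition fails:
\begin{align}
 t\,\sigma(B_y(t))\leq t^\gamma|B_y(t)|\qquad\text{for all }0<t\leq\tau.
 \label{eq:good-distance}
\end{align}
A ball violating \eqref{eq:good-distance} satisfies
$|B_y(t)|t^{-2p}\leq\tau^\gamma\sigma(B_y(t))$. Vitali's lemma gives
$\cH_{B'}(E')\leq C\tau^\gamma$.

\textbf{Step (3). Splitting at all smaller scales.}
Fix $y\in B'\setminus E'$ and $t\leq\tau$. Let $b_t$ be harmonic on $B_y(t)$
with $b-b_t\in H^1_0(B_y(t))$. The maximum principle gives $|b-b_t|\leq2t$.
Integrating by parts against the measure $\Delta b$, we obtain
\begin{align}
 \fint_{B_y(t)}|\nabla(b-b_t)|^2
 =\fint_{B_y(t)}\langle\nabla b,\nabla(b-b_t)\rangle\leq2t^\gamma.
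 \label{eq:replacement}
\end{align}
In particular $\fint_{B_y(t)}\bigl||\nabla b_t|^2-1\bigr|\leq Ct^{\gamma/2}$.
By (A3), (A4) and \eqref{eq:good-distance},
\begin{align*}
 \sup_{B_y(t/2)}|\nabla b_t|\leq C,\qquad
 t^2\fint_{B_y(t/2)}\bigl(|\Hess b_t|^2+|\Hess u|^2\bigr)\leq Ct^{\gamma/2}.
\end{align*}
Apply the Poincar\'e inequality to $\Gamma(u,b_t)$ and use
\eqref{eq:replacement}. The mean oscillation of $\Gamma(u,b)$ on $B_y(t/2)$ is
then at most $Ct^{\gamma/4}$. Let $A$ be the mean of $\Gamma(u,b)$ on
$B_y(\tau/2)$. Summing over dyadic scales and using \eqref{eq:replacement}
again, we get
\begin{align}
 \fint_{B_y(t/2)}|\Gamma(u,b_t)-A|\leq C\tau^{\gamma/4}\qquad(0<t\leq\tau).
 \label{eq:Gram-constant}
\end{align}

By \eqref{eq:transversal} and (A1), $A$ is within $C\tau^{-n}\eta^{1/2}$ of a
matrix $\bigl(\begin{smallmatrix}I&a\\a^T&1\end{smallmatrix}\bigr)$ with
$|a|\leq\frac34$. Given $\tau$, choose $\eta$ so small that $A\geq\frac15I$.
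By \eqref{eq:Gram-constant}, the harmonic map $A^{-1/2}(u,b_t)$ shows that
$B_y(t/2)$ is $(k+1,C\tau^{\gamma/4})$-split. It remains to fix $\tau$ with
$C\tau^{\gamma/4}<\min\{\varepsilon,\delta'\}$ and to put $\rho=\tau/200$.
\end{proof}

We now select the scale at which Lemma~\ref{lem:new-direction} will be used.
Let $B$ have radius $r\leq1$, let $0\leq k<n$, and let $u:20B\to\R^k$ be smooth
with $|\nabla u|\leq L$. For $z\in B$, define
\begin{align}
 s(z)=\max\bigl\{d(z,z'): d(z,z')\leq2r,\
 |u(z)-u(z')|\leq\tfrac12d(z,z')\bigr\}.
 \label{eq:scale}
\end{align}
The maximum exists by compactness. It is positive because $du_z$ has a
nontrivial kernel.

\begin{lemma}\label{lem:packing}
Let $z_i\in B$ and $s_i=s(z_i)$. If the balls $B_{z_i}(c_0s_i/5)$ are disjoint,
then $\sum_is_i^k\leq Cr^k$.
\end{lemma}

\begin{proof}
Put $c=c_0/5$, and let $D_i\subset\R^k$ be the ball with center $u(z_i)$ and
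radius $cs_i/4$. Suppose that $D_i$ meets $D_l$, where $l\neq i$, and put
$d=d(z_i,z_l)\leq2r$. Disjointness gives $d\geq c\max\{s_i,s_l\}$. Hence
$|u(z_i)-u(z_l)|\leq d/2$, and \eqref{eq:scale} gives $d\leq\min\{s_i,s_l\}$.

For fixed $i$, all such $l$ therefore satisfy $s_l\geq cs_i$. The corresponding
balls $B_{z_l}(c^2s_i)$ are disjoint and lie in $B_{z_i}(2s_i)$. By (A1) there
are at most $C$ of them. If $k=0$, this bounds the total number of indices. If
$k\geq1$, the $D_i$ have bounded overlap and lie in a Euclidean ball of radius
$(L+1)r$, and we compare volumes.
\end{proof}

\section{Summation over scales and the estimate under collapse}\label{sec:global}

Fix a ball $B^0=B_o(R)$ with $R\leq1$, and let
\begin{align*}
 \cB=\{B_x(r):d(o,x)+4r\leq4R\}.
\end{align*}
Then $B^0\in\cB$, and $\lambda B\subset\lambda B^0$ for $B\in\cB$ and
$\lambda\geq4$. If $B\in\cB$ has radius $r$, every ball with center in $2B$ and
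radius at most $r/2$ is again in $\cB$.

For $B=B_x(r)\in\cB$ put
\begin{align}
 \Phi(B)=|B|^{1-p}\,r^{jp}\,h(B)^p,
 \label{eq:gauge}
\end{align}
where $j$ and $h$ are chosen in one of two ways.
\begin{enumerate}[label=(\Roman*)]
\item $j=n-2$ and $h\equiv1$.
\item $j=n-1$, $p<\frac12$, and $h(B)^2=\sup_{s\geq r}\fint_{B_x(s)}e$. Here
$e$ is a bounded function with $e\geq1$ on $8B^0$ and $e=0$ elsewhere.
\end{enumerate}
The constants below do not depend on $e$.

\begin{lemma}\label{lem:sum}
Let $B\in\cB$ have radius $r$. Let $B_i$ be disjoint balls with centers in $2B$
and radii $r_i\leq r/10$. If
$\sum_i(|B_i|/|B|)(r/r_i)^{2p}\leq\varepsilon\leq1$, then
\begin{align}
 \sum_i\Phi(5B_i)\leq C\varepsilon^{1/2}\Phi(B).
 \label{eq:sum-content}
\end{align}
If $p<\frac12$, then without this smallness assumption
\begin{align}
 \sum_i\Phi(5B_i)\leq C\Bigl(\sum_i(r_i/r)^j\Bigr)^p\Phi(B).
 \label{eq:sum-packing}
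\end{align}
\end{lemma}

\begin{proof}
Put $m_i=|B_i|/|B|$ and $a_i=m_ih(5B_i)/h(B)$. By (A1), $\sum m_i\leq C$. We
claim that $\sum a_i\leq C$, which needs proof only in case (II).

Radii $s>12R$ do not affect the supremum defining $h(5B_i)$, because of the
support of $e$. By (A1), radii $r\leq s\leq12R$ contribute at most $Ch(B)^2$.
Radii $s\leq r$ contribute at most $\inf_{B_i}e^*$, where $e^*$ is the
uncentered maximal function of $e\mathbf 1_{3B}$ over balls of radius at most
$r$. The weak maximal inequality and Kolmogorov's inequality give
\begin{align*}
 \fint_{3B}(e^*)^{1/2}\leq C\Bigl(\fint_{3B}e\Bigr)^{1/2}\leq Ch(B).
\end{align*}
The claim follows, since the $B_i$ are disjoint subsets of $3B$.

By definition and (A1),
\begin{align*}
 \frac{\Phi(5B_i)}{\Phi(B)}\leq Ca_i^p\,m_i^{1-2p}\,(r_i/r)^{jp}.
\end{align*}
H\"older's inequality with exponents $1/p$, $1/(1-2p)$, $1/p$ proves
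\eqref{eq:sum-packing}.

For \eqref{eq:sum-content}, use $(r_i/r)^n\leq Cm_i$. In case (I) the displayed
ratio is at most $Cm_i(r/r_i)^{2p}$, and we sum. In case (II) it is at most
$Ca_i^pm_i^{1-p}(r/r_i)^p$. Since $p/(1-p)\leq2p$, H\"older's inequality bounds
the sum by
\begin{align*}
 C\Bigl(\sum_im_i(r/r_i)^{p/(1-p)}\Bigr)^{1-p}
 \leq C\varepsilon^{1-p}\leq C\varepsilon^{1/2}.
\end{align*}
\end{proof}

Let $f\geq0$ be a Borel function which is bounded on $4B^0$, and let $\nu$ be
the outer measure associated with $f\dd\mu$. Define
\begin{align*}
 M_k(\delta)=\sup_{B=B_x(r)\in\cB}
 \frac{\nu\bigl(B\cap\cG_k(\delta,r)\bigr)}{\Phi(B)}.
\end{align*}
This number is finite, because $h\geq1$ and $|B|\leq Cr^n$. There is
$\varepsilon_0(n,p)>0$ such that, for $B\in\cB$ of radius $r$,
\begin{align}
 X\subset B\cap\cG_k(\delta,r),\quad \cH_B(X)<\varepsilon\leq\varepsilon_0
 \quad\Longrightarrow\quad
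 \nu(X)\leq C\varepsilon^{1/2}M_k(\delta)\Phi(B).
 \label{eq:absorb}
\end{align}
Indeed, take a cover of $X$ whose sum in \eqref{eq:content} is less than
$\varepsilon$. Its radii are at most $r/10$ by \eqref{eq:small-radii}. Choose a
disjoint subfamily whose fivefold enlargements cover $X$. Since
$X\subset\cG_k(\delta,r')$ for all $r'\leq r$, we can apply the definition of
$M_k(\delta)$ to each enlarged ball and sum by \eqref{eq:sum-content}.

\begin{lemma}\label{lem:last-stage}
There is $\delta_*(n,p)\in(0,\bar\delta]$ with the following property. Let
$R^2\leq\delta_*$ and $1\leq k\leq n$. Suppose that
\begin{align}
 \nu\bigl(B\cap\{\Gamma(w)\geq\tfrac12I\}\bigr)\leq A\Phi(B)
 \label{eq:hypothesis}
\end{align}
for every $B\in\cB$ and every harmonic $w:20B\to\R^k$ with $|\nabla w|\leq L$.
Then $M_k(\delta_*)\leq2A$.
\end{lemma}

\begin{proof}
Let $B\in\cB$ have radius $r$ and meet $\cG_k(\delta_*,r)$. Take the map and
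the set $E$ from Lemma~\ref{lem:propagation}. Use \eqref{eq:hypothesis} on
$B\setminus E$ and \eqref{eq:absorb} on $E\cap\cG_k(\delta_*,r)$. Taking the
supremum over $B$ gives
$M_k(\delta_*)\leq A+C\delta_*^{1/4}M_k(\delta_*)$. For small $\delta_*$ the
last term is absorbed.
\end{proof}

\begin{lemma}\label{lem:induction}
Let $p<\frac12$, $0\leq k\leq j$ and $\delta'>0$. There are $\delta>0$ and
$C'$, depending only on $n,p,\delta'$, such that $R^2\leq\delta$ implies
$M_k(\delta)\leq C'M_{k+1}(\delta')$.
\end{lemma}

\begin{proof}
Let $\varepsilon\leq\varepsilon_0$ be a constant to be fixed in terms of $n$
and $p$. Take $\eta$ and $\rho$ from Lemma~\ref{lem:new-direction}. Choose
$\delta\leq\bar\delta$ so small that the bounds in
Lemma~\ref{lem:propagation} satisfy $C\delta^{1/2}<\varepsilon$ and
$C\delta^{1/4}\leq\eta$.

Let $B\in\cB$ have radius $r$, and suppose that $X=B\cap\cG_k(\delta,r)$ is
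nonempty. Take $u$ and $E$ from Lemma~\ref{lem:propagation}. By
\eqref{eq:absorb},
\begin{align}
 \nu(X\cap E)\leq C\varepsilon^{1/2}M_k(\delta)\Phi(B).
 \label{eq:first-bad}
\end{align}

Define $s(z)$ by \eqref{eq:scale}. Vitali's lemma gives points
$z_i\in X\setminus E$ such that the balls $B_i'=B_{z_i}(c_0s_i)$, with
$s_i=s(z_i)$, cover $X\setminus E$, while the balls $\frac15B_i'$ are disjoint.
Since $k\leq j$ and $s_i\leq2r$, Lemma~\ref{lem:packing} gives
$\sum s_i^j\leq Cr^j$. By \eqref{eq:sum-packing},
\begin{align}
 \sum_i\Phi(B_i')\leq C\Phi(B).
 \label{eq:fibre-sum}
\end{align}
This constant does not depend on $\varepsilon$, $\delta$ or $\delta'$.

By \eqref{eq:propagation} with $t=4s_i$, Lemma~\ref{lem:new-direction} applies
to each $B_i'\in\cB$. Hence \eqref{eq:absorb} gives
\begin{align*}
 \nu\bigl((X\cap B_i')\setminus\cG_{k+1}(\delta',\rho s_i)\bigr)
 \leq C\varepsilon^{1/2}M_k(\delta)\Phi(B_i').
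\end{align*}
Next cover $B_i'$ by at most $C\rho^{-n}$ balls of radius $\rho s_i$, centered
in $B_i'$, whose fifths are disjoint. By \eqref{eq:sum-packing},
\begin{align*}
 \nu\bigl(B_i'\cap\cG_{k+1}(\delta',\rho s_i)\bigr)
 \leq C\rho^{-np}M_{k+1}(\delta')\Phi(B_i').
\end{align*}
Sum these two estimates using \eqref{eq:fibre-sum}, add \eqref{eq:first-bad},
and take the supremum over $B$:
\begin{align*}
 M_k(\delta)\leq C\varepsilon^{1/2}M_k(\delta)+C\rho^{-np}M_{k+1}(\delta').
\end{align*}
Here $C=C(n,p)$, so we may fix $\varepsilon$ with
$C\varepsilon^{1/2}\leq\frac12$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $p<\frac12$. There is $r_0(n,p)\in(0,1)$ such that, if $R\leq r_0$ and the
hypothesis \eqref{eq:hypothesis} holds with $k=j+1$, then
$\nu(B^0)\leq CA\Phi(B^0)$.
\end{proposition}

\begin{proof}
Put $\delta_{j+1}=\delta_*$. Use Lemma~\ref{lem:induction} to choose
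$\delta_j,\dots,\delta_0$ in this order, and put $r_0=\min_k\delta_k^{1/2}$.
Since $\cG_0=M$, Lemmas~\ref{lem:induction} and~\ref{lem:last-stage} give
\begin{align*}
 \nu(B^0)/\Phi(B^0)\leq M_0(\delta_0)\leq CM_{j+1}(\delta_*)\leq2CA.
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After scaling, the radius is one and $\Ric\geq-g$. We apply
Proposition~\ref{prop:reduction} twice.

\textbf{Step (1). The set where $n-1$ gradients are independent.}
Let $B^0$ be any ball of radius $R\leq r_0$, and let $u:20B^0\to\R^{n-1}$ be
harmonic with $|\nabla u|\leq L$. Use choice (II), with
\begin{align*}
 e=e_u\mathbf 1_{8B^0},\qquad f=|\Rm|^p\,\mathbf 1_{\{\Gamma(u)\geq\frac12I\}}.
\end{align*}
Let $B\in\cB$ have radius $r$, and let $w:20B\to\R^n$ be harmonic with
$|\nabla w|\leq L$. Proposition~\ref{prop:curvature} and $|B|\leq Cr^n$ give
\begin{align*}
 \nu\bigl(B\cap\{\Gamma(w)\geq\tfrac12I\}\bigr)
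 \leq C|B|r^{-p}h(B)^p\leq C\Phi(B).
\end{align*}
This is \eqref{eq:hypothesis} with $k=n=j+1$. By \eqref{eq:energy},
$h(B^0)\leq C/R$. Proposition~\ref{prop:reduction} therefore yields
\begin{align}
 \int_{B^0\cap\{\Gamma(u)\geq\frac12I\}}|\Rm|^p\leq C|B^0|^{1-p}R^{(n-2)p}.
 \label{eq:codim-one}
\end{align}

\textbf{Step (2). The whole ball.}
Now use choice (I), with $f=|\Rm|^p$. Since \eqref{eq:codim-one} holds for
every ball of radius at most $r_0$, it gives \eqref{eq:hypothesis} with
$k=n-1=j+1$. Hence
\begin{align*}
 \int_{B^0}|\Rm|^p\leq C|B^0|^{1-p}R^{(n-2)p}\qquad(R\leq r_0).
\end{align*}
By (A1), $B_x(1)$ is covered by at most $C$ balls of radius $r_0$, each of
volume at most $C|B_x(1)|$. Thus $\int_{B_x(1)}|\Rm|^p\leq C|B_x(1)|^{1-p}$,
which is \eqref{eq:main}. The last assertion follows from $|B_x(1)|\leq C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
For $p=\frac13$, the left side of \eqref{eq:main} is at least $\theta^3$.
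\end{proof}

\section{The noncollapsed estimate}

With a lower volume bound, quantitative stratification takes the place of
Lemma~\ref{lem:new-direction}, and every $p<1$ is allowed.

\begin{proof}[Proof of Theorem~\ref{thm:noncollapsed}]
By scaling, covering and volume comparison, we may assume $\Ric\geq-g$. Use
choice (I) in \eqref{eq:gauge}, with $f=|\Rm|^p$. Let $B$ have radius $r\leq1$,
and let $w:20B\to\R^n$ be harmonic with $|\nabla w|\leq L$. Apply
Proposition~\ref{prop:curvature} and \eqref{eq:energy} with
$u=(w_1,\dots,w_{n-1})$:
\begin{align*}
 \int_{B\cap\{\Gamma(w)\geq\frac12I\}}|\Rm|^p\leq C|B|r^{-2p}\leq C\Phi(B).
\end{align*}
In case (I), Lemma~\ref{lem:last-stage} holds for all $p<1$. It shows that
every ball $B$ of radius $t\leq t_0:=\delta_*^{1/2}$ satisfies
\begin{align}
 \nu\bigl(B\cap\cG_n(\delta_*,t)\bigr)\leq C\Phi(B)\leq Ct^{n-2p}.
 \label{eq:regular-ball}
\end{align}

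Put $t_i=2^{-i}t_0$, $Z_i=B_x(1)\setminus\cG_n(\delta_*,t_i)$ for $i\geq0$, and
$Z_{-1}=B_x(1)$. By Theorem~\ref{thm:stratification} and (A1), $Z_{i-1}$ is
covered by $C(n,v,p)t_i^{2-n}$ balls of radius $t_i$. In particular
$\bigcap_iZ_i$ has measure zero. Applying \eqref{eq:regular-ball} to these
balls, we obtain
\begin{align*}
 \int_{B_x(1)}|\Rm|^p\leq\sum_{i\geq0}\nu(Z_{i-1}\setminus Z_i)
 \leq C(n,v,p)\sum_{i\geq0}t_i^{2-2p}.
\end{align*}
The series converges because $p<1$. Division by $|B_x(1)|\geq v$ completes the
proof.
\end{proof}

\section{Appendix}

We state the known results used above. Let $(M^n,g)$ be complete with
$\Ric\geq-g$. Let $B$ be a ball of radius $r\leq1000$, and let
$\frac54\leq\lambda\leq2$. In (A1)--(A6), $C$ depends only on $n$.

\begin{enumerate}[label=\textbf{(A\arabic*)},leftmargin=*]
\item \emph{Bishop--Gromov comparison.} We have $|B|\leq Cr^n$, and
$|B_y(s)|\geq C^{-1}(s/r)^n|B|$ for $y\in2B$ and $s\leq r$. Consequently,
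maximal functions over balls of bounded radius are of weak type $(1,1)$.

\item \emph{Poincar\'e and Sobolev inequalities} \cite{Buser,SC}. For $a=1,2$,
\begin{align*}
 \fint_B\Bigl|F-\fint_BF\Bigr|^a\leq Cr^a\fint_B|\nabla F|^a.
\end{align*}
For $\psi\in H_0^1(B)$,
\begin{align*}
 \Bigl(\fint_B|\psi|^{\frac{2n}{n-2}}\Bigr)^{\frac{n-2}n}
 \leq C\fint_B\bigl(r^2|\nabla\psi|^2+\psi^2\bigr).
\end{align*}
If $\frac32B\neq M$, the term $\psi^2$ can be omitted. Indeed, the extension of
$\psi$ by zero then vanishes on a ball of radius $r/2$ inside $2B$, and the
Poincar\'e inequality on $2B$ applies.

\item \emph{Gradient and mean value estimates} \cite{CY,LS}. If $P$ is harmonic
on $\lambda B$, then
\begin{align*}
 \sup_B|\nabla P|^2\leq C\fint_{\lambda B}|\nabla P|^2,\qquad
 \sup_B|\nabla P|\leq\frac Cr\fint_{\lambda B}|P|.
\end{align*}

\item \emph{Cutoff functions} \cite[Theorem~6.33]{CC96}. There is
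$\varphi\in C_c^\infty(\lambda B)$ with $0\leq\varphi\leq1$, $\varphi=1$ on
$B$, and $r|\nabla\varphi|+r^2|\Delta\varphi|\leq C$. Let $P$ be harmonic on
$\lambda B$ and let $a$ be any constant. Integrating Bochner's formula against
$\varphi$ gives
\begin{align*}
 \fint_B\bigl(|\Hess P|^2+(\Ric+g)(\nabla P,\nabla P)\bigr)
 \leq C\fint_{\lambda B}
 \Bigl(\frac{\bigl||\nabla P|^2-a\bigr|}{r^2}+|\nabla P|^2\Bigr).
\end{align*}

\item \emph{Segment inequality} \cite[Theorem~2.11]{CC96}. Let $F\geq0$, and
let $\xi_{y'y}$ be the minimizing geodesic from $y'$ to $y$, which is unique
for almost every pair. Then
\begin{align*}
 \fint_B\fint_B\Bigl(\int_{\xi_{y'y}}F\Bigr)\dd\mu(y')\dd\mu(y)
 \leq Cr\fint_{2B}F.
\end{align*}

\item \emph{Laplacian comparison.} A distance function $b=d(y',\cdot)$
satisfies $\Delta b\leq C(1+1/b)$ on $M\setminus\{y'\}$ in the sense of
distributions.
\end{enumerate}

The last result is used only for Theorem~\ref{thm:noncollapsed}.

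\begin{theorem}\label{thm:stratification}
Let $(M^n,g)$ be complete with $\Ric\geq-g$ and $|B_x(1)|\geq v>0$. For
$\delta>0$ and $0<t\leq1$, the set $B_x(1)\setminus\cG_n(\delta,t)$ can be
covered by $C(n,v,\delta)t^{2-n}$ balls of radius $t$.
\end{theorem}

This is the codimension-two estimate of Cheeger, Jiang and Naber
\cite[Theorem~1.7]{CJN}, in our notation. Call $B_y(s)$
$(n-1,\eta)$-symmetric if it is $\eta s$-close, in the pointed
Gromov--Hausdorff sense, to the ball of radius $s$ about a vertex of a metric
cone $\R^{n-1}\times C(Z)$. Let $S_{\eta,\tau}$ be the set of $y$ for which no
$B_y(s)$ with $\tau\leq s<1$ has this property. Their theorem bounds the volume
of the $\tau$-neighborhood of $S_{\eta,\tau}\cap B_x(1)$ by
$C(n,v,\eta)\tau^2$.

Noncollapsed limits have no singularities in codimension one
\cite[Theorem~6.2]{CC97}. So for small $\eta$, an $(n-1,\eta)$-symmetric ball
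is close to a Euclidean ball. By volume convergence and almost volume rigidity
\cite{Colding}, together with Bishop--Gromov comparison, the same holds for all
concentric balls whose radius is less than a definite fraction of $s$. These
balls carry harmonic splitting maps \cite{CC96}. Thus there are $\eta,c>0$,
depending only on $n,v,\delta$, such that
$B_x(1)\setminus S_{\eta,\tau}\subset\cG_n(\delta,c\tau)$. The covering bound
now follows from (A1) and the lower volume bound.

\end{document}
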